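\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}

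\title{Counting Conjugate Self-Dual $\ell$-Adic Local Systems on a Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a smooth projective curve over a finite field. In every rank, we give a formula for the number of irreducible $\ell$-adic local systems on $X$ that are self-dual, or conjugate self-dual with respect to an \'etale double covering. The formula is an identity of generating series, whose other side counts indecomposable vector bundles with the same symmetry. This extends the counting formulas of Drinfeld and Yu for $\GL_n$ to the parameters attached to unitary, orthogonal and symplectic groups, in all characteristics. The proof computes the trace of the duality on the Hall algebra of $X$ in two ways.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $X$ is a smooth, projective, geometrically connected curve of genus $g\ge1$ over $\FF_q$. Its base changes to $\FF_{q^m}$ and $\bar\FF_q$ are denoted by $X_m$ and $\bar X$. A local system is a lisse $\bar{\mathbb Q}_\ell$-sheaf, with $\ell\nmid q$.

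\subsection{Background}\hfill

Let $\cL_n$ be the set of isomorphism classes of irreducible local systems of rank $n$ on $\bar X$. The Frobenius $\Fr$ permutes $\cL_n$, and $\Fr^m$ has a finite number $C_n(X_m)$ of fixed points. Drinfeld \cite{Dr} computed $C_2(X_m)$ and found that it varies with $m$ like the number of points of a variety. Deligne \cite{De} conjectured such a Lefschetz formula in general, and Deligne and Flicker \cite{DF} proved one for principal unipotent local monodromy. For projective curves, the problem was solved in every rank by Yu \cite{Yu}. He derived from the Arthur--Lafforgue trace formula an explicit identity between the numbers $C_n(X_m)$ and the numbers of indecomposable vector bundles. The latter had been computed by Schiffmann \cite{Sc} and Mellit \cite{Me}.

For unitary, orthogonal and symplectic groups, the basic objects are the irreducible local systems that are self-dual or conjugate self-dual. Over $\mathbb Q$, the analogous cusp forms of level one have been counted in small ranks by Chenevier and Renard \cite{CR} and by Ta\"ibi \cite{Ta}. Over function fields, Jakob and Yun \cite{JY} have related indecomposable $G$-bundles to Higgs bundles for general $G$, but we know of no counterpart of Yu's identity in the literature. The purpose of this article is to prove one.

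\subsection{Conjugate Self-Dual Local Systems}\hfill

Let $\tau$ be an automorphism of the scheme $X$ with $\tau^2=1$. It is allowed to act non-trivially on $\FF_q$. We assume that
\begin{equation}\label{theta}
\text{there is a line bundle $\vartheta$ on $X$ with $\vartheta^{2}\cong\Omega_X$ and $\tau^*\vartheta\cong\vartheta$.}
\end{equation}
The canonical class of a curve over a finite field is always a square \cite[XIII, \S12, Theorem 13]{We}. Hence (\ref{theta}) holds in the following two cases, in the second one by pull-back from $X/\tau$.
\begin{itemize}
\item[(i)] $\tau=1$. This is the orthogonal and symplectic case.
\item[(ii)] $X\to X/\tau$ is an \'etale double covering, possibly an extension of the field of constants. This is the case of an everywhere unramified unitary group.
\end{itemize}

For a vector bundle or a local system $E$ on $X$, put $\sigma E=\tau^*E^\vee$. We call $E$ \emph{$\sigma$-stable} if $\sigma E\cong E$. Counting isomorphism classes, define
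\begin{align*}
A_n&=\#\{\text{$\sigma$-stable indecomposable vector bundles of rank $n$ on $X$}\},\\
B_n&=\tfrac12\,\#\{\text{$\sigma$-stable irreducible local systems of rank $n$ on $X$}\}.
\end{align*}
Indecomposability and irreducibility are meant on $X$, not on $\bar X$. By \cite{La}, $2B_n$ is also the number of $\sigma$-stable everywhere unramified cuspidal automorphic representations of $\GL_n$ over $\FF_q(X)$.

\subsection{The Generating Series}\hfill

Put
$$
\Phi(z)=\exp\Big(\sum_{n,m\ge1}\frac{n\,C_n(X_m)}{m}z^{nm}\Big),\qquad
\Psi(z)=\prod_{n\ge1}\Big(\frac{1+z^n}{1-z^n}\Big)^{B_n}.
$$
The series $\Phi$ does not involve $\sigma$. It is known: by \cite[Th\'eor\`eme 1.1]{Yu}, $C_n(X_m)$ is a universal polynomial in the $m$-th powers of $q$ and of the Weil numbers of $X$. For a partition $\lambda=(1^{m_1},2^{m_2},\ldots)$, write
$$
S_k(\lambda)=\sum_{l\ge1}m_l\min(k,l).
$$

\subsection{Main Theorem and Its Consequences}\hfill

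\begin{Thm}\label{main}
Under the assumption (\ref{theta}), we have
\begin{equation}\label{eq-main}
\prod_{n\ge1}\Big(\frac{1+t^n}{1-t^n}\Big)^{A_n}
=\sum_{\lambda=(1^{m_1},2^{m_2},\ldots)}t^{|\lambda|}\prod_{k\ge1}\,[z^{m_k}]\Big(\Psi(z)\,\Phi(z^2)^{(g-1)S_k(\lambda)}\Big),
\end{equation}
where $\lambda$ runs over all partitions and $[z^m]$ extracts the coefficient of $z^m$.
\end{Thm}

This identity can be solved for $B_n$, and the solution is affine in the $A_m$.

\begin{Cor}\label{linear}
We have $B_n=A_n+\sum_{m<n}u_{n,m}A_m+v_n$, where $u_{n,m}$ and $v_n$ are universal polynomials over $\mathbb Q$ in the numbers $(g-1)C_j(X_k)$ with $2jk\le n$. They do not depend on $\tau$.
\end{Cor}

For example, with $x=(g-1)C_1(X)$ and $y=(g-1)(C_1(X_2)+4C_2(X))$,
\begin{equation}\label{low}
\begin{aligned}
B_1&=A_1,& B_3&=A_3-(1+x)A_1,\\
B_2&=A_2-A_1-x,\qquad& B_4&=A_4-(1+2x)A_2+xA_1-x^2-x-y.
\end{aligned}
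\end{equation}
We also obtain a twisted form of the Lefschetz property.

\begin{Cor}\label{lef}
Suppose that $\tau$ is $\FF_q$-linear. Let $C^+_n(m)$ be the number of elements of $\cL_n$ fixed by both $\sigma$ and $\Fr^m$, and let $C^-_n(m)$ be the number fixed by $\sigma\Fr^m$. Then each function $m\mapsto C_n^\pm(m)$ is a finite sum $\sum_jc_j\beta_j^m$ with $c_j\in\mathbb Q$.
\end{Cor}

\begin{Rem}
If $\tau=1$ and $n$ is odd, twisting by the determinant shows that there are $B_n/B_1$ irreducible local systems of rank $n$ with monodromy in $\SO_n$. If $n$ is even, $2B_n$ counts the orthogonal and the symplectic ones together, and we do not separate them. We do not evaluate $A_n$ in terms of Weil numbers, nor do we prove that the $c_j$ are integers.
\end{Rem}

The proof does not use the trace formula. We compute the trace of $\sigma$ on the functions supported on a large finite set of vector bundles. In the basis of bundles, this trace counts $\sigma$-stable multisets of indecomposable bundles. We construct a filtration whose graded space has a second basis permuted by $\sigma$, indexed by multisets of cuspidal data.

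Several ingredients are borrowed. The description of the Hall algebra as a shuffle algebra is due to Kapranov, Schiffmann and Vasserot \cite{Ka,KSV}. Our filtration is a version of the Gordon filtration of Feigin and Stoyanovsky \cite{SF}, and the products over columns in Lemma \ref{lift} follow \cite{FHHSY}. A condition on the absolute values of the zeros of the shuffle kernel, supplied here by the Riemann hypothesis, was used in \cite{Ne,NSS}. Evaluating a polynomial in the truncation parameter at zero is Arthur's device \cite{Ar}. The quotient (\ref{ratio}) has the same shape as the series that Shu \cite{Shu} attaches to the $\sigma$-stable characters of $\GL_n(\FF_q)$.

\subsection*{Organisation of the Article}\hfill

The results that we quote are stated in Section \ref{S-pre}. The proof then has three steps.
\begin{itemize}
\item[(1)] In Section \ref{S-hall}, we describe $\sigma$ and the truncation in terms of symmetric Laurent polynomials.
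\item[(2)] In Section \ref{S-str}, we determine the graded pieces of the filtration.
\item[(3)] In Section \ref{S-two}, we replace numbers of lattice points by volumes, and compute the volumes.
\end{itemize}
The theorem and its corollaries are deduced in Section \ref{S-comp}, which ends with the ranks $n\le4$.

\section{Preliminaries}\label{S-pre}

\subsection{Cusp Forms}\label{ss-cusp}\hfill

We regard unramified automorphic forms as functions on isomorphism classes of vector bundles, and put $(\sigma\varphi)(E)=\varphi(\sigma E)$. Two cuspidal representations are inertially equivalent if they differ by a twist $z^{\deg}$, with $z\in\CC^*$. Let $I$ be the set of inertial classes of everywhere unramified cuspidal representations of all the groups $\GL_r$. We call its elements \emph{colours}. A colour $i$ has a rank $r_i$, and there are finitely many colours of each rank. The twists that fix a member of $i$ form a cyclic group, whose order $f_i$ divides $r_i$.

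Fix $\bar{\mathbb Q}_\ell\cong\CC$. By \cite{La} and Clifford theory, the colours with $(r_i,f_i)=(r,f)$ correspond to the $\Fr$-orbits of length $f$ in $\cL_{r/f}$; see \cite[\S2]{Yu}. The correspondence commutes with $\sigma$, because it is characterised by Hecke eigenvalues.

Choose $\pi_i\in i$ with central character of finite order, in such a way that $\sigma\pi_i\cong\pi_{\sigma i}$. This is possible when $\sigma i=i$: if $\sigma\pi\cong\pi\otimes z^{\deg}$, twist $\pi$ by a square root of $z$. The $\sigma$-stable members of such a class are the $\pi_i\otimes z^{\deg}$ with $z^{2f_i}=1$, so there are exactly two. It follows that
\begin{equation}\label{products}
\Phi(z)=\prod_{i\in I}(1-z^{r_i})^{-r_i/f_i},\qquad
\Psi(z)=\prod_{\sigma i=i}\frac{1+z^{r_i}}{1-z^{r_i}}.
\end{equation}

Let $\varphi_i$ be a spherical vector of $\pi_i$. It is unique up to a scalar by multiplicity one, and $\varphi_i(E\otimes L)=\omega_i(L)\varphi_i(E)$ for a character $\omega_i$ of the Picard group. Consider the groupoid of bundles $E$ of rank $r$ equipped with a complete flag whose successive quotients are identified with $\vartheta^{r-1},\vartheta^{r-3},\ldots,\vartheta^{1-r}$. An object $E_\bullet$ has extension classes $x_1,\ldots,x_{r-1}\in H^1(X,\Omega_X)=\FF_q$. For non-trivial additive characters $\psi_a$, put
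$$
W(\varphi)=\sum_{E_\bullet}\frac{\varphi(E)}{|\Aut E_\bullet|}\prod_a\psi_a(x_a).
$$
Cusp forms are generic, and an unramified Whittaker function does not vanish at its base point. Thus $W(\varphi_i)\ne0$; see \cite{FGKV}. We normalise $\varphi_i$ by $W(\varphi_i)=1$.

\subsection{Rankin--Selberg $L$-Functions}\label{ss-L}\hfill

Put $N_{ij}=(g-1)r_ir_j$. Let $L_{ij}(u)\in1+u\CC[[u]]$ be the $L$-function of $\pi_i^\vee\times\pi_j$ in the variable $u=q^{-s}$. Our convention in rank one is $L_{ij}(u)=\sum_{D\ge0}(\omega_j/\omega_i)(\mathcal O(D))u^{\deg D}$. We use the following facts \cite[Appendice B and Th\'eor\`eme VI.10]{La}.
\begin{itemize}
\item[(L1)] The product $L_{ij}(u)\big((1-u^{f_i})(1-(qu)^{f_i})\big)^{\delta_{ij}}$ is a polynomial in $u^{f_i}$, and also in $u^{f_j}$. Its zeros lie on the circle $|u|=q^{-1/2}$.
\item[(L2)] $L_{ij}(u)=\omega_i(\Omega_X)^{-r_j}\omega_j(\Omega_X)^{r_i}(qu^2)^{N_{ij}}L_{ji}(1/qu)$.
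\end{itemize}

\subsection{The Hall Algebra}\label{ss-H}\hfill

Let $\cH_n$ be the space of finitely supported complex functions on the set of bundles of rank $n$. It has the non-degenerate bilinear form $(h,h')=\sum_Eh(E)h'(E)/|\Aut E|$. The space $\cH=\bigoplus_n\cH_n$ is an associative algebra under
$$
(h'*h'')(E)=\sum_{E'\subset E}q^{(r''d'-r'd'')/2}\,h'(E')\,h''(E/E').
$$
Here $E'$ runs over subbundles, and $(r',d')$ and $(r'',d'')$ are the ranks and degrees of $E'$ and $E/E'$. The map $\sigma$ is an anti-automorphism that preserves the form. Let $e_{i,d}$ be the restriction of $\varphi_i$ to bundles of degree $d$, and put $e_i(z)=\sum_de_{i,d}z^d$. We use two standard facts; see \cite[II.2.1]{MW} and \cite{Ka,KSV}.
\begin{itemize}
\item[(H1)] The $e_{i,d}$ lie in $\cH$ and generate it. So do their complex conjugates $\bar e_{i,d}$.
\item[(H2)] Let $d_b\in f_{j_b}\ZZ$. The series
$\big(\bar e_{j_1,d_1}*\cdots*\bar e_{j_{s'},d_{s'}},\ e_{i_1}(z_1)*\cdots*e_{i_s}(z_s)\big)$
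vanishes unless $(j_b)$ is a rearrangement of $(i_a)$. In that case it is a non-zero constant, independent of the order of the $i_a$, times
$$
\sum_{a_1\prec\cdots\prec a_s}z_{a_1}^{d_1}\cdots z_{a_s}^{d_s}\prod_{a<b,\ b\prec a}M_{i_ai_b}(z_b/z_a),
\qquad M_{ij}(u)=q^{-N_{ij}}\frac{L_{ij}(u)}{L_{ij}(u/q)}.
$$
The sum is over the total orders $\prec$ on $\{1,\ldots,s\}$ with $i_{a_b}=j_b$ for all $b$, and $M_{ij}(u)$ is expanded at $u=0$.
\end{itemize}
Statement (H2) is the scalar product formula for pseudo-Eisenstein series, combined with the Gindikin--Karpelevich formula.

\section{The Action of $\sigma$ on the Hall Algebra}\label{S-hall}
In this section we choose the shuffle kernel so that $\sigma$ acts without signs. This is the only place where the invariance of $\vartheta$ is needed.

\subsection{The Generators}\hfill

\begin{Lem}\label{gen}
We have $\sigma e_i(z)=e_{\sigma i}(z^{-1})$, and $e_{i,d}=0$ unless $f_i\mid d$.
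\end{Lem}
\begin{proof}
Rescaling the identifications of the successive quotients by elements of $\FF_q^*$ shows that $W$ does not depend on the characters $\psi_a$. Fix an isomorphism $\tau^*\vartheta\cong\vartheta$. Then $\sigma$ maps the groupoid of \S\ref{ss-cusp} onto itself, and replaces $x_a$ by the image of $x_{r-a}$ under an additive bijection of $\FF_q$. Hence $W(\sigma\varphi)=W(\varphi)$, and so $\sigma\varphi_i=\varphi_{\sigma i}$.

If $z^{f_i}=1$, then $z^{\deg}\varphi_i$ is proportional to $\varphi_i$. The two are equal, since $W$ only involves bundles of degree zero. This gives the second assertion.
\end{proof}

\subsection{The Shuffle Algebra}\hfill

Put $\gamma_{ij}=N_{ij}+\delta_{ij}f_i$, and define
\begin{align*}
\Lambda_{ij}(u)&=\omega_i(\vartheta)^{r_j}\omega_j(\vartheta)^{-r_i}\,u^{-N_{ij}}L_{ij}(u/q),\\
Q_{ij}(u)&=\Lambda_{ij}(u)\big((1-u^{f_i})(1-(q/u)^{f_i})\big)^{\delta_{ij}},\\
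\kappa_{ij}(u)&=\big((1-(qu)^{f_i})(1-(q/u)^{f_i})\big)^{\delta_{ij}},\\
\zeta_{ij}(u)&=\kappa_{ij}(u)\Lambda_{ij}(u)=Q_{ij}(u)\Big(\frac{1-(qu)^{f_i}}{1-u^{f_i}}\Big)^{\delta_{ij}}.
\end{align*}
By (L2),
\begin{equation}\label{fe}
\Lambda_{ij}(u)=\Lambda_{ji}(q/u),\qquad Q_{ij}(u)=Q_{ji}(q/u),\qquad M_{ij}(u)=\zeta_{ji}(1/u)/\zeta_{ij}(u).
\end{equation}
By (L1) and (\ref{fe}), $Q_{ij}$ is a Laurent polynomial with extreme exponents $\pm\gamma_{ij}$, and \emph{its zeros lie on the circle $|u|=q^{1/2}$}. We have $L_{\sigma j,\sigma i}=L_{ij}$, and (\ref{theta}) gives $\omega_{\sigma i}(\vartheta)=\omega_i(\vartheta)^{-1}$. Therefore
\begin{equation}\label{sig-ker}
Q_{\sigma j,\sigma i}=Q_{ij},\qquad\zeta_{\sigma j,\sigma i}=\zeta_{ij}.
\end{equation}

Let $J$ be a finite set in which each element $a$ has a colour $i_a$. Write $r_a$, $f_a$, $\gamma_{ab}$ for $r_{i_a}$, $f_{i_a}$, $\gamma_{i_ai_b}$. For a vector $x$ and a set $S$ of indices, $x_S$ means $\sum_{a\in S}x_a$. Put $R_J=\CC[z_a^{\pm f_a}:a\in J]$. Let $\fS_J$ be the group of colour-preserving permutations of $J$, and let $\Sym$ be the sum over this group. Abbreviate $\zeta_{ab}=\zeta_{i_ai_b}(z_b/z_a)$, and for a total order $<$ on $J$ put $\zeta_<=\prod_{a<b}\zeta_{ab}$. We use the same abbreviations for the other kernels. Define
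$$
\cS_J=\text{the span of all }\Sym(H\zeta_<),\quad\text{with $H\in R_J$ and $<$ a total order on $J$}.
$$
Symmetrisation removes the simple poles, so $\cS_J\subset R_J^{\fS_J}$. Suppose that $J=J_1\sqcup\cdots\sqcup J_m$, that $F_j\in\cS_{J_j}$, and that $U\in R_J$ is invariant under $\prod_j\fS_{J_j}$. It is immediate from the definition that
\begin{equation}\label{shuffle}
\Sym\Big(UF_1\cdots F_m\prod_{j<j'}\ \prod_{a\in J_j,\,b\in J_{j'}}\zeta_{ab}\Big)\in\cS_J.
\end{equation}

For $h\in\cH_n$ and $J=\{1<\cdots<s\}$ with $r_J=n$, put
$$
P_J(h)=\zeta_<\cdot\big(h,\ e_{i_1}(z_1)*\cdots*e_{i_s}(z_s)\big).
$$
Let $\sigma J$ be the set $J$ with the colours $\sigma i_a$. Apart from the assertion about $\sigma$, the next statement is the main theorem of \cite{KSV} in our normalisation.

\begin{Prop}\label{iso}
The series $P_J(h)$ is independent of the order on $J$. The maps $P_J$ define an isomorphism $\cH_n\cong\bigoplus_J\cS_J$, where $J$ runs over the isomorphism classes of coloured sets with $r_J=n$. Moreover,
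$$P_J(\sigma h)(z)=P_{\sigma J}(h)(z^{-1}).$$
\end{Prop}
\begin{proof}
Let $h=\bar e_{j_1,d_1}*\cdots*\bar e_{j_s,d_s}$ with $d_b\in f_{j_b}\ZZ$. By (H2), $P_J(h)=0$ unless $J$ can be listed as $a_1\prec\cdots\prec a_s$ with colours $j_1,\ldots,j_s$. In that case (\ref{fe}) shows that $P_J(h)$ is a non-zero multiple of $\Sym(z_{a_1}^{d_1}\cdots z_{a_s}^{d_s}\zeta_\prec)$. By (H1), the map is therefore well defined and surjective. An element of its kernel is orthogonal to all products of the $e_{i,d}$, so it vanishes. The last formula follows from Lemma \ref{gen} and (\ref{sig-ker}) by reversing the order.
\end{proof}

\subsection{Truncation}\hfill

Fix $n\ge1$. A \emph{polygon} is a function $p:\{0,\ldots,n\}\to\RR$ with $p(0)=0$ and $p(r)=p(n-r)$. Polygons form a vector space with coordinates $p(r)$, $1\le r\le n/2$. We call $p$ \emph{$M$-concave} if
$$2p(r)-p(r-1)-p(r+1)>M\qquad(0<r<n).$$
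A bundle of rank $n$ is \emph{$p$-bounded} if it has degree $0$ and each subbundle of rank $r$ has degree at most $p(r)$. These bundles form a finite set, which $\sigma$ preserves. Let $\cH(p)$ be the space of functions on this set.

Suppose that $p$ is $(2g-2)$-concave, and that $E$ has degree $0$ but is not $p$-bounded. Choose $r$ at which the Harder--Narasimhan polygon of $E$ exceeds $p$ by the largest amount. At $r$, the slope of this polygon drops by more than $2g-2$. By Serre duality,
\begin{equation}\label{split}
E=E'\oplus E'',\qquad\operatorname{rk}E'=r,\qquad\deg E'>p(r),\qquad\Ext^1(E'',E')=0.
\end{equation}

For $F\in R_J$ and $S\subset J$, let $\deg_SF$ be the largest value of $x_S$ over the monomials $z^x$ of $F$. Put $\gamma(S)=\sum_{a\in S,\,b\notin S}\gamma_{ab}$. Let $\cS_J(p)$ be the space of $F\in\cS_J$ that are homogeneous of degree $0$ and satisfy
$$
\deg_SF\le p(r_S)+\gamma(S)\qquad\text{for all }S\subset J.
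$$

\begin{Lem}\label{window}
Suppose that $p$ is $(2g-2)$-concave.
\begin{itemize}
\item[(i)] Let $E$, of rank $n$ and degree $0$, be a direct sum of indecomposable bundles of ranks $n_a$ and degrees $d_a$. Then $E$ is $p$-bounded if and only if $d_S\le p(n_S)$ for all $S$.
\item[(ii)] The isomorphism of Proposition \ref{iso} identifies $\cH(p)$ with $\bigoplus_J\cS_J(p)$.
\end{itemize}
\end{Lem}
\begin{proof}
Part (i) follows from (\ref{split}) and the Krull--Schmidt theorem.

For (ii), order $J$ so that $S$ is an initial segment. Then $\zeta_<$ is a monomial of $S$-degree $\gamma(S)$ times an invertible power series in the ratios $z_b/z_a$ with $a<b$. These ratios have $S$-degree at most $0$. Let $h$ be supported in degree $0$. Then all $P_J(h)$ lie in $\cS_J(p)$ if and only if $h$ is orthogonal to every product $e_{i_1,d_1}*\cdots*e_{i_s,d_s}$ that has an initial segment $S$ with $d_S>p(r_S)$.

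Such a product vanishes on $p$-bounded bundles, so the condition holds for $h\in\cH(p)$. Conversely, let $E$ be as in (\ref{split}). Its characteristic function $1_E$ is a multiple of $1_{E'}*1_{E''}$. By (H1), it is a linear combination of such products. So the condition forces $h(E)=0$.
\end{proof}

\section{Strings}\label{S-str}
In this section we filter $\cS_J(p)$ by restricting polynomials to geometric progressions of ratio $q$, and we find the graded pieces.

\subsection{Definitions}\hfill

A \emph{string} in $J$ is a non-empty list $\alpha=(a_1,\ldots,a_k)$ of distinct elements of one colour $i$. Put $k_\alpha=k$, $n_\alpha=kr_i$ and $f_\alpha=f_i$. A \emph{decomposition} $\bl$ is a partition of $J$ into strings. We write $\bl\cong\bmu$ if two decompositions have the same number of strings of each colour and length. Put $\nu(\bl)=\sum_\alpha k_\alpha^2$. Let $\ev_\bl$ be the substitution
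$$
z_{a_s}=q^{\,s-(k+1)/2}\,y_\alpha,\qquad\alpha=(a_1,\ldots,a_k)\in\bl.
$$
It maps $\cS_J$ to $R_\bl$, the ring of Laurent polynomials in the $y_\alpha^{f_\alpha}$ that are invariant under permutations of strings of equal colour and length. We also write $\Sym$ for the sum over these permutations. Note that $\ev_\bl$ kills no denominator of a $\zeta_{ab}$, and that
\begin{equation}\label{kill}
\ev_\bl\zeta_{a_{s+1}a_s}=\ev_\bl\kappa_{a_{s+1}a_s}=\ev_\bl\kappa_{a_sa_{s+1}}=0.
\end{equation}
We call $F\in\cS_J$ \emph{$\bl$-pure} if $\ev_\bmu F=0$ whenever $\bmu\not\cong\bl$ and $\nu(\bmu)\ge\nu(\bl)$.

Let $\alpha=(a_1,\ldots,a_k)$ and $\beta=(b_1,\ldots,b_l)$ be distinct strings of $\bl$, of colours $i$ and $j$. With the substitution $\ev_\bl$ understood, put
\begin{equation}\label{D1}
D_{\alpha\beta}=\prod_{s,t}\kappa_{a_sb_t}\prod_{s<t}\Lambda_{a_sb_t}\prod_{t<s}\Lambda_{b_ta_s},\qquad
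c_{\alpha\beta}=N_{ij}\min(k,l).
\end{equation}
Both are symmetric in $\alpha$ and $\beta$. Let $D_\bl$ be the product of the $D_{\alpha\beta}$ over unordered pairs. By (\ref{fe}),
\begin{equation}\label{shift}
Q_{b_ta_s}=Q_{a_sb_{t+1}}\quad(t<l),\qquad Q_{b_ta_s}=Q_{a_{s-1}b_t}\quad(s>1),
\end{equation}
and likewise for $\Lambda$. Suppose that $k\le l$. Then the last two products in $D_{\alpha\beta}$ combine into $\prod_s\prod_{t\ge2}\Lambda_{a_sb_t}$. Cancelling the denominators against the $\kappa$'s, we obtain
\begin{equation}\label{D2}
D_{\alpha\beta}=\prod_{s=1}^k\prod_{t=2}^lQ_{a_sb_t}\cdot
\prod_{s=1}^k\Big(\big(1-(qz_{b_l}/z_{a_s})^{f_i}\big)\big(1-(qz_{a_s}/z_{b_1})^{f_i}\big)\Big)^{\delta_{ij}}.
\end{equation}
Thus $D_{\alpha\beta}$ is a Laurent polynomial in $y_\beta/y_\alpha$ with extreme exponents $\pm m_{\alpha\beta}$, where
$$m_{\alpha\beta}=kl\gamma_{ij}-c_{\alpha\beta}.$$
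Let $\sigma\bl$ be the decomposition of $\sigma J$ obtained by reversing every string. By (\ref{sig-ker}) and (\ref{shift}), passing to $\sigma\bl$ and inverting the variables preserves the first product in (\ref{D2}). It exchanges the two kinds of factors in the second. Hence
\begin{equation}\label{sig-D}
D_{\sigma\bl}(y^{-1})=D_\bl(y).
\end{equation}

\subsection{The Graded Pieces}\hfill

\begin{Lem}\label{div}
Let $F\in\cS_J$, and suppose that $\ev_\bmu F=0$ whenever $\nu(\bmu)>\nu(\bl)$. Then $\ev_\bl F\in D_\bl R_\bl$.
\end{Lem}
\begin{proof}
Since $D_\bl\in R_\bl$, it is enough to prove divisibility in $\CC[y_\alpha^{\pm1}]$. Factors attached to different pairs of strings are coprime, so we fix $\alpha$ and $\beta$ with $k\le l$.

The first product in (\ref{D2}) vanishes only where $|z_{b_1}/z_{a_1}|\in q^{1/2+\ZZ}$. It is therefore coprime to the second product, and to all denominators of the $\zeta_{ab}$. Now $F$ is a sum of terms $H\zeta_<$. By (\ref{kill}), such a term survives $\ev_\bl$ only if every string is increasing for $<$. Consider a surviving term, and let $t\ge2$. If $a_s<b_t$, the term contains the factor $Q_{a_sb_t}$. Otherwise $b_{t-1}<b_t<a_s$, and it contains $Q_{b_{t-1}a_s}=Q_{a_sb_t}$. Different pairs $(s,t)$ use different factors of $\zeta_<$. So the first product divides $\ev_\bl F$.

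Suppose that $i=j$. The second product has $2k$ distinct simple zeros as a function of $(y_\beta/y_\alpha)^{f_i}$. Recall that $F$ depends only on the $f_i$-th powers of the variables of colour $i$. Where $z_{a_s}=qz_{b_l}$, the two strings can be regrouped as $(b_1,\ldots,b_l,a_s,\ldots,a_k)$ and $(a_1,\ldots,a_{s-1})$. Where $z_{b_1}=qz_{a_s}$, they can be regrouped as $(a_1,\ldots,a_s,b_1,\ldots,b_l)$ and $(a_{s+1},\ldots,a_k)$. Empty lists are discarded. In both cases the longer string grows, so $\nu$ increases and $\ev_\bl F$ vanishes there.
\end{proof}

\begin{Lem}\label{column}
Put $\kappa_J=\prod_{\{a,b\}\subset J}\kappa_{ab}$. Then $\kappa_JH\in\cS_J$ for every $H\in R_J^{\fS_J}$.
\end{Lem}
\begin{proof}
Given a point of $(\CC^*)^J$, order $J$ so that $|z_a|$ is non-increasing. Then $|z_b/z_a|\le1$ for $a<b$, so $Q_<$ does not vanish at that point. By the Nullstellensatz, $1=\sum_<H_<Q_<$ for some $H_<\in R_J$. Hence
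$$
|\fS_J|\,\kappa_JH=\sum_<\Sym(HH_<\,\kappa_JQ_<).
$$
This lies in $\cS_J$, because $\kappa_JQ_<\in\zeta_<R_J$.
\end{proof}

\begin{Lem}\label{lift}
For every $H\in R_\bl$, there is a $\bl$-pure $F\in\cS_J$ with $\ev_\bl F=D_\bl H$.
\end{Lem}
\begin{proof}
Let the \emph{column} $J_s$ be the set of $s$-th entries of the strings of $\bl$. Take symmetric $H_s\in R_{J_s}$. By Lemma \ref{column} and (\ref{shuffle}),
$$
F=\Sym\Big(\prod_s\kappa_{J_s}H_s\prod_{s<t}\ \prod_{a\in J_s,\,b\in J_t}\zeta_{ab}\Big)\in\cS_J.
$$
Each term of this sum distributes $J$ among the columns. By (\ref{kill}), it survives $\ev_\bmu$ only if the column number increases strictly along each string of $\bmu$. Counting the elements of colour $i$ in the first $m$ columns then gives
$$
\sum_{\alpha\in\bl\text{ of colour }i}\min(k_\alpha,m)\le\sum_{\beta\in\bmu\text{ of colour }i}\min(k_\beta,m).
$$
Since $k^2=k+2\sum_{m\ge1}(k-\min(k,m))$, we get $\nu(\bmu)\le\nu(\bl)$. Equality forces all these inequalities to be equalities. Then $\bmu\cong\bl$, and the $s$-th entry of each string lies in column $s$. So $F$ is $\bl$-pure, and (\ref{D1}) gives
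$$
\ev_\bl F=c\,D_\bl\prod_s\ev_\bl H_s.
$$
The constant $c$ is a positive integer times a product of values $\zeta_{ii}(q^e)$ with $e\ge1$, so $c\ne0$.

The products $\prod_s\ev_\bl H_s$ span a subalgebra of $R_\bl$. Take power sums for $H_s$ and use descending induction on $s$. We find that this subalgebra contains the sum of the $y_\alpha^d$ over the strings of colour $i$ and length exactly $s$, for every $d\in f_i\ZZ$. These sums generate $R_\bl$.
\end{proof}

\subsection{Compatibility with Truncation}\hfill

For a set $S$ of strings of $\bl$, let $\tilde S\subset J$ be their union, and put $c(S)=\sum_{\alpha\in S,\,\beta\notin S}c_{\alpha\beta}$. Let $R_\bl(p)$ be the span of the $\Sym(y^d)$ with
\begin{equation}\label{ineq}
d_\alpha\in f_\alpha\ZZ,\qquad\sum_\alpha d_\alpha=0,\qquad d_S\le p(n_S)+c(S)\quad\text{for all }S.
\end{equation}
We have $\deg_SD_\bl=\gamma(\tilde S)-c(S)$. Therefore
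\begin{equation}\label{into}
F\in\cS_J(p)\ \text{ and }\ \ev_\bl F=D_\bl H\quad\Longrightarrow\quad H\in R_\bl(p).
\end{equation}

\begin{Prop}\label{strict}
There is an $M\ge2g-2$, depending only on $X$ and $n$, with the following property. If $p$ is $M$-concave and $H\in R_\bl(p)$, then there is a $\bl$-pure $F\in\cS_J(p)$ with $\ev_\bl F=D_\bl H$.
\end{Prop}
\begin{proof}
There are finitely many $J$ and $\bl$ of rank $n$. The constants $M_0$, $M_1$, $M_2$ below are chosen in this order, independently of $p$ and $d$. Put
$$K_{ij}(u)=u^{\gamma_{ij}+\delta_{ij}f_i}\kappa_{ij}(u)Q_{ij}(u).$$
This is a polynomial with non-zero constant term, and $K_{ij}/\zeta_{ij}$ is a Laurent polynomial. For two strings of any lengths, (\ref{D2}) and (\ref{shift}) give
\begin{equation}\label{G}
\ev_\bl\prod_{a\in\alpha,\,b\in\beta}K_{ab}=D_{\alpha\beta}\,(y_\beta/y_\alpha)^{m_{\alpha\beta}}\,G_{\alpha\beta},
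\end{equation}
where $G_{\alpha\beta}$ is a polynomial in $y_\beta/y_\alpha$ with non-zero constant term.

Let $d$ belong to the finite set (\ref{ineq}). We lift $\Sym(y^d)$ by induction on $\|d\|^2=\sum_\alpha d_\alpha^2/n_\alpha$.

\emph{Step 1: construction.} Sort the strings by decreasing slope $d_\alpha/n_\alpha$. Cut the list wherever consecutive slopes differ by more than $M_0$. This gives \emph{clusters} $\bl_1,\ldots,\bl_m$, with underlying sets $J_1,\ldots,J_m$. For elements or for strings, the symbol $\prec$ now means ``lies in a strictly earlier cluster than''. Define $e$ by
$$y^e=y^d\prod_{\alpha\prec\beta}(y_\alpha/y_\beta)^{m_{\alpha\beta}}.$$
Then $e_\alpha\in f_\alpha\ZZ$. By Lemma \ref{lift}, there is a homogeneous $\bl_j$-pure $F_j\in\cS_{J_j}$ with $\ev_{\bl_j}F_j=D_{\bl_j}\Sym(\prod_{\alpha\in\bl_j}y_\alpha^{e_\alpha})$. By (\ref{shuffle}),
$$
F=\Sym\Big(F_1\cdots F_m\prod_{a\prec b}K_{ab}\Big)
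$$
lies in $\cS_J$. It is homogeneous of degree $0$.

Within a cluster, the slopes differ by at most $nM_0$. So only finitely many vectors $(e_\alpha)_{\alpha\in\bl_j}$ occur, up to adding integer multiples of $(n_\alpha)$. We choose one lift $F_j$ for each of them, and obtain the others by multiplying by powers of $\prod_{a\in J_j}z_a^{r_a}$. There is then an $M_1$ such that every monomial $z^x$ of $F_1\cdots F_m\prod K_{ab}$ satisfies
\begin{equation}\label{close}
x_a/r_a-x_b/r_b\le M_1\qquad\text{unless }a\prec b.
\end{equation}

\emph{Step 2: evaluation.} By (\ref{kill}), a term of $F$ survives $\ev_\bmu$ only if it puts each string of $\bmu$ inside one cluster. Then $\bmu$ is a union of decompositions $\bmu_j$, and purity of $F_j$ gives $\bmu_j\cong\bl_j$ or $\nu(\bmu_j)<\nu(\bl_j)$. Thus $F$ is $\bl$-pure. By (\ref{G}), $\ev_\bl F/D_\bl$ is a positive multiple of $\Sym(y^d\prod_{\alpha\prec\beta}G_{\alpha\beta})$.

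Apart from $y^d$, the monomials of $y^d\prod G_{\alpha\beta}$ are of the form $y^{d'}=y^d\prod_{\alpha\prec\beta}(y_\beta/y_\alpha)^{t_{\alpha\beta}}$. The integers $t_{\alpha\beta}\ge0$ are not all zero, and they are bounded independently of $M_0$. Hence $\|d'\|^2\le\|d\|^2-2M_0+O(1)$. We fix $M_0$ so large that $\|d'\|<\|d\|$. Then $\ev_\bl F/D_\bl$ is a non-zero multiple of $\Sym(y^d)$ plus terms of smaller norm.

\emph{Step 3: the degree bounds.} Let $z^x$ be as in (\ref{close}). Choose $T\subset J$ maximising $x_T-\gamma(T)-p(r_T)$. We claim that the maximum is at most $0$. Let $M_2$ bound all the numbers $\gamma(T)$, and take $M\ge M_1+2M_2$. For $a\in T$ and $b\notin T$, maximality gives
$$
x_a\ge p(r_T)-p(r_T-r_a)-M_2,\qquad x_b\le p(r_T+r_b)-p(r_T)+M_2.
$$
By concavity, $x_a/r_a-x_b/r_b>M-2M_2\ge M_1$, so $a\prec b$. It follows that $T=\tilde S$, where $S=\bl_1\cup\cdots\cup\bl_j$ for some $j\ge0$. The factors $K_{ab}$ cannot raise the $T$-degree, so
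$$
x_T\le e_S=d_S+\gamma(T)-c(S)\le p(r_T)+\gamma(T).
$$
This proves the claim, and hence $F\in\cS_J(p)$. By (\ref{into}), the terms of smaller norm in Step 2 lie in $R_\bl(p)$. They lift by induction, and therefore so does $\Sym(y^d)$.
\end{proof}

\begin{Thm}\label{trace}
Let $p$ be $M$-concave, with $M$ as in Proposition \ref{strict}. Consider the multisets of triples $\alpha=(i,k,d)\in I\times\ZZ_{>0}\times\ZZ$ that satisfy $\sum_\alpha n_\alpha=n$ and (\ref{ineq}). The trace of $\sigma$ on $\cH(p)$ is the number of those that are stable under $(i,k,d)\mapsto(\sigma i,k,-d)$.
\end{Thm}
\begin{proof}
Identify $\cH(p)$ with $\bigoplus_J\cS_J(p)$ by Lemma \ref{window}. Let $\mathcal F_v$ be the common kernel of the $\ev_\bmu$ with $\nu(\bmu)>v$. This filtration is finite, exhaustive and stable under $\sigma$. We have $\mathcal F_0=0$, since $\ev_\bmu$ is injective when all strings have length one. By Lemma \ref{div}, (\ref{into}) and Proposition \ref{strict}, the maps $F\mapsto\ev_\bl F/D_\bl$ induce an isomorphism
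$$
\mathcal F_v/\mathcal F_{v-1}\cong\bigoplus_{\nu(\bl)=v}R_\bl(p),
$$
with $\bl$ taken up to isomorphism. The monomial symmetric functions form a basis of the right hand side, indexed by the multisets in the statement with $\sum k_\alpha^2=v$. By Proposition \ref{iso} and (\ref{sig-D}), $\sigma$ permutes this basis as indicated.
\end{proof}

\section{Two Lemmas on Lattice Points}\label{S-two}
The two expressions for the trace are instances of one counting problem, which we now treat abstractly.

\subsection{Systems}\hfill

A \emph{system} is a set $O$ with an involution $\sigma$, together with the following data:
\begin{itemize}
\item ranks $n_o=n_{\sigma o}\in\ZZ_{>0}$, with finitely many $o$ of each rank;
\item cosets $\Delta_o\subset\ZZ$ of subgroups $f_o\ZZ$, with $f_o>0$ and $\Delta_{\sigma o}=-\Delta_o$;
\item numbers $c_{oo'}=c_{o'o}=c_{\sigma o,o'}\ge0$.
\end{itemize}
Let $T_n(p)$ be the number of multisets of pairs $(o_a,d_a)$, with $d_a\in\Delta_{o_a}$, that have total rank $n$, are stable under $(o,d)\mapsto(\sigma o,-d)$, and satisfy $d_S\le p(n_S)+c(S)$ for all $S$. Here $c(S)=\sum_{a\in S,\,b\notin S}c_{o_ao_b}$, as before.

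Call $(w,o)\in\fS_s\times O^s$ \emph{admissible} if $o_{w(a)}=\sigma o_a$ for all $a$, and $0\in\Delta_{o_a}$ whenever $a$ lies in a cycle of odd length. Its rank is $\sum_an_{o_a}$. The numbers $f$ and $c$ are constant along the cycles of $w$, so we write $f_Z$ and $c_{ZZ'}$ for cycles $Z$ and $Z'$. Let $\mathcal E$ be the set of cycles of even length. Put
$$
\Pi_{w,o}(p)=\{d\in\RR^s\mid d_{w(a)}=-d_a\text{ for all }a,\ \ d_S\le p(n_S)+c(S)\text{ for all }S\}.
$$
Such a vector $d$ vanishes on the odd cycles. Choose signs $\epsilon_a$ that alternate along each even cycle, and use the coordinates $\eta_Z=\sum_{a\in Z}\epsilon_ad_a$, for $Z\in\mathcal E$. The conditions $d_a\in\Delta_{o_a}$ then define a coset $\Gamma_{w,o}$ of the lattice $\prod_Z|Z|f_Z\ZZ\subset\RR^{\mathcal E}$.

A stable multiset of size $s$ arises from exactly $s!$ pairs formed by a listing of it and a permutation $w$ realising $\sigma$. Hence
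\begin{equation}\label{burnside}
T_n(p)=\sum_s\frac1{s!}\sum_{(w,o)}\#\big(\Pi_{w,o}(p)\cap\Gamma_{w,o}\big),
\end{equation}
where $(w,o)$ runs over the admissible pairs of rank $n$. With volumes taken in $\RR^{\mathcal E}$, define
$$
V_n(p)=\sum_s\frac1{s!}\sum_{(w,o)}\frac{\vol\Pi_{w,o}(p)}{\prod_{Z\in\mathcal E}|Z|f_Z},\qquad
V(t)=1+\sum_{n\ge1}V_n(0)\,t^n.
$$
If $\mathcal E$ is empty and $p$ is concave, the polytope is a point, of volume $1$.

\subsection{From Lattice Points to Volumes}\hfill

\begin{Lem}\label{average}
Suppose that, for some $M$, two systems have the same $T_n(p)$ for all $M$-concave $p$. Then they have the same $V_n(0)$.
\end{Lem}
\begin{proof}
Fix $(w,o)$ with $e=|\mathcal E|>0$, and let $p$ be concave. The function $b(S)=p(n_S)+c(S)$ is submodular. By \cite{Ed}, the support function of the polytope $\{d\mid\sum d_a=0,\ d_S\le b(S)\}$ is linear on each chamber of the braid arrangement, and takes the value $b(S)$ at the indicator vector $1_S$. The function $b$ is invariant under $w$ and under complementation, so this polytope is stable under the orthogonal map $-w$. Its fixed part $\Pi(p)=\Pi_{w,o}(p)$ is therefore its orthogonal projection to the fixed subspace.

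A covector $\xi\in\RR^{\mathcal E}$ corresponds to the vector with entries $\epsilon_a\xi_Z$ on the even cycles and $0$ elsewhere. So the support function of $\Pi(p)$ is linear on each chamber $\Sigma$ of the arrangement $\xi_Z=0$, $\xi_Z=\pm\xi_{Z'}$. The rays $\xi_1,\ldots,\xi_e$ of $\Sigma$ correspond to vectors $1_{S_j}-1_{wS_j}$, where $\varnothing\ne S_1\subsetneq\cdots\subsetneq S_e$ and $S_e\cap wS_e=\varnothing$. The vertex $v_\Sigma(p)$ attached to $\Sigma$ is given by
$$
\langle\xi_j,v_\Sigma(p)\rangle=2p(n_{S_j})+2c(S_j),\qquad1\le j\le e.
$$
Since $0<n_{S_1}<\cdots<n_{S_e}\le n/2$, the linear part of $p\mapsto v_\Sigma(p)$ is rational and \emph{surjective}. Brion's formula \cite{Br} reads
\begin{equation}\label{brion}
\int_{\Pi(p)}\exp(2\pi\sqrt{-1}\langle\xi,\eta\rangle)\,d\eta=\sum_\Sigma\frac{\exp(2\pi\sqrt{-1}\langle\xi,v_\Sigma(p)\rangle)}{\theta_\Sigma(\xi)},
\end{equation}
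where $\theta_\Sigma$ is a product of $e$ linear forms independent of $p$. Letting $\xi\to0$, we see that $\vol\Pi(p)$ is a polynomial on the cone of concave polygons. By continuity, this includes $p=0$.

Let $\rho$ be a random polygon with independent coordinates, each a sum of $n$ independent uniform variables on $[0,N]$. Here $N$ is a sufficiently divisible positive integer. Let $p$ be so concave that $p+\rho$ is always $M$-concave; we may assume $M\ge0$. The function $\chi(\eta)=\Pr(\eta\in\Pi(p+\rho))$ has compact support. It is continuous, because the inequality attached to each ray is an equality with probability zero.

The Fourier transform $\hat\chi$ is the average of (\ref{brion}). Averaging multiplies the term indexed by $\Sigma$ by
$$
\prod_{1\le r\le n/2}\Big(\frac{\exp(2\pi\sqrt{-1}N\ell_r(\xi))-1}{2\pi\sqrt{-1}N\ell_r(\xi)}\Big)^{n},
$$
where $\ell_r(\xi)$ is the coefficient of $p(r)$ in $\langle\xi,v_\Sigma(p)\rangle$. Let $\xi\ne0$ lie in the lattice dual to $\prod_Z|Z|f_Z\ZZ$. Then all $N\ell_r(\xi)$ are integers, and one of them is non-zero by surjectivity. So the factor above vanishes at $\xi$ to order at least $n>e$. Approaching $\xi$ along a generic line gives $\hat\chi(\xi)=0$.

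The periodisation of $\chi$ is therefore constant. In other words, the expected number of points of $\Gamma_{w,o}$ in $\Pi(p+\rho)$ is the expected volume divided by the covolume. Take one $N$ for all $(w,o)$ of both systems. By (\ref{burnside}), each system satisfies
$$
\mathbb E\,T_n(p+\rho)=\mathbb E\,V_n(p+\rho)
$$
for $p$ in a non-empty open set. Averaging over $\rho$ preserves the top-degree part of a polynomial, so it is injective on polynomials. Hence the two polynomials $V_n$ coincide.
\end{proof}

\subsection{Sum of Volumes}\hfill

\begin{Lem}\label{volume}
Let $\operatorname{odd}(w)$ be the number of odd cycles of $w$. Then
$$
V(t)^2=\sum_{s\ge0}\frac1{s!}\sum_{(w,o)\text{ admissible}}t^{\sum_an_{o_a}}\,2^{\operatorname{odd}(w)}\prod_{Z\in\mathcal E}\Big(\frac2{f_Z}\sum_{Z'}c_{ZZ'}|Z'|\Big),
$$
where $Z'$ runs over all cycles of $w$, including $Z$.
\end{Lem}
\begin{proof}
For $p=0$, the polytope $\{\sum d_a=0,\ d_S\le c(S)\}$ is the Minkowski sum, over $a<b$, of the segments $[-c_{o_ao_b},c_{o_ao_b}]\cdot(1_a-1_b)$. We project to $\RR^{\mathcal E}$ and collect parallel segments. Put $b_{ZZ'}=2c_{ZZ'}|Z||Z'|$. Then $\Pi_{w,o}(0)$ is a translate of the zonotope generated by the following vectors:
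\begin{itemize}
\item[(a)] $\frac12b_{ZZ'}(1_Z+1_{Z'})$ and $\frac12b_{ZZ'}(1_Z-1_{Z'})$, for each pair of distinct even cycles;
\item[(b)] $b_{ZZ'}1_Z$, for $Z$ even and $Z'$ odd;
\item[(c)] $\frac12b_{ZZ}1_Z$, for $Z$ even.
\end{itemize}
The vector (c) comes from the $|Z|^2/4$ pairs in $Z$ with opposite signs.

The volume of a zonotope is the sum of $|\det|$ over the bases among its generators. View the vectors (a) of a basis as signed edges of a graph on $\mathcal E$. Each component is either a tree carrying one vector of type (b) or (c), or a graph with exactly one circuit. Leave aside the scalar factors. A tree has $|\det|=1$. A graph with one circuit has $|\det|=2$ for half of the choices of signs, and $0$ for the other half.

Now sum over the signs, and orient each edge towards the distinguished vector or towards and around the circuit. Each edge outside the circuit gets weight $b_{ZZ'}$. A circuit of length at least $3$ gets the product of its $b_{ZZ'}$, shared between its two orientations. A circuit of length $2$ gets $\frac12b_{ZZ'}^2$. Regard (b) as an arrow from $Z$ to $Z'$, and (c) as a loop. We obtain
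$$
\vol\Pi_{w,o}(0)=\sum_\psi2^{-\operatorname{cyc}(\psi)}\prod_{Z\in\mathcal E}b_{Z\psi(Z)},
$$
where $\psi$ runs over all maps from $\mathcal E$ to the set of cycles of $w$, and $\operatorname{cyc}(\psi)$ is the number of periodic orbits of $\psi$.

So $V(t)$ is the exponential generating series of the triples $(w,o,\psi)$, with the weight
$$
t^{\sum_an_{o_a}}\,2^{-\operatorname{cyc}(\psi)}\prod_{Z\in\mathcal E}2c_{Z\psi(Z)}|\psi(Z)|/f_Z.
$$
This weight is multiplicative over the connected components of the graph of $\psi$. By the exponential formula, squaring the series doubles the weight of each component. A component contains either exactly one periodic orbit of $\psi$ or exactly one odd cycle of $w$, and not both. Squaring thus replaces $2^{-\operatorname{cyc}(\psi)}$ by $2^{\operatorname{odd}(w)}$. The sum over $\psi$ now factorises, which gives the formula.
\end{proof}

\section{Computation of the Number of Local Systems}\label{S-comp}

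\subsection{The Formula}\hfill

\begin{proof}[Proof of Theorem \ref{main}]
We compare two systems. For the first, choose a line bundle $\mathcal N$ of positive degree with $\tau^*\mathcal N\cong\mathcal N$. Let $O$ be the set of indecomposable bundles modulo tensoring by powers of $\mathcal N$. Let $\Delta_o$ be the set of degrees in the class $o$, and put $c=0$. Consecutive Harder--Narasimhan slopes of an indecomposable bundle differ by at most $2g-2$, so there are finitely many classes of each rank. The pairs $(o,d)$ with $d\in\Delta_o$ are exactly the indecomposable bundles. For sufficiently concave $p$, Lemma \ref{window} (i) shows that $T_n(p)$ is the number of $\sigma$-stable $p$-bounded bundles. This is the trace of $\sigma$ on $\cH(p)$.

For the second system, take $O=I\times\ZZ_{>0}$, with
$$
\sigma(i,k)=(\sigma i,k),\qquad n_{(i,k)}=kr_i,\qquad\Delta_{(i,k)}=f_i\ZZ,\qquad c_{(i,k),(j,l)}=(g-1)r_ir_j\min(k,l).
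$$
By Theorem \ref{trace}, its $T_n(p)$ is the same trace. By Lemma \ref{average}, the two systems have the same $V(t)$. We compute $V(t)^2$ for each by Lemma \ref{volume}.

In the first system, only permutations without even cycles contribute. An odd cycle is labelled by a $\sigma$-stable indecomposable bundle. Hence
$$
V(t)^2=\exp\Big(\sum_{n\ge1}A_n\sum_{j\text{ odd}}\frac2j\,t^{nj}\Big)=\prod_{n\ge1}\Big(\frac{1+t^n}{1-t^n}\Big)^{A_n}.
$$

In the second system, write $o_a=(i_a,k_a)$. Attach to $o$ the partition $\lambda$ with multiplicities $m_k=\sum_{a:\,k_a=k}r_{i_a}$. Then $|\lambda|$ is the rank of $o$, and an even cycle through $(i,k)$ has weight $2(g-1)S_k(\lambda)r_i/f_i$. Once $\lambda$ is fixed, the weight of a cycle does not depend on the other cycles. By the exponential formula, the pairs $(w,o)$ attached to $\lambda$ contribute
$$
t^{|\lambda|}\prod_k\,[z^{m_k}]\exp\Big(\sum_{\sigma i=i}\ \sum_{j\text{ odd}}\frac2j\,z^{jr_i}+(g-1)S_k(\lambda)\sum_{i\in I}\frac{r_i}{f_i}\sum_{j\text{ even}}\frac2j\,z^{jr_i}\Big).
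$$
By (\ref{products}), the exponential equals $\Psi(z)\Phi(z^2)^{(g-1)S_k(\lambda)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
Take half the logarithm of (\ref{eq-main}), and consider the coefficient of $t^n$. On the left it is $\sum A_{n/j}/j$, summed over the odd divisors $j$ of $n$. On the right it is $B_n$ plus a universal polynomial in the $B_m$ with $m<n$ and the $(g-1)C_j(X_k)$ with $2jk\le n$.

By the proof of Lemma \ref{volume}, the right hand side is the sum over the connected triples $(w,o,\psi)$. This is a formal identity, valid when the $B_m$ and the coefficients of $(g-1)\log\Phi$ are indeterminates. A connected triple has at most one odd cycle, so the polynomial is affine in the $B_m$. The corollary follows by induction on $n$.
\end{proof}

\subsection{Extension of the Base Field}\hfill

\begin{proof}[Proof of Corollary \ref{lef}]
Call a function of $m$ \emph{exponential} if it has the stated form. Such functions form a $\mathbb Q$-algebra, stable under $m\mapsto km$, and it contains $C_n(X_m)$ by \cite{Yu}. We apply Corollary \ref{linear} to two families. The first is $(X_m,\tau)$. The second is $X_{2m}$, with $\tau$ composed with the non-trivial automorphism of $\FF_{q^{2m}}/\FF_{q^m}$. Both satisfy (\ref{theta}). On objects over $\bar X$, their Frobenius and their duality act as
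$$(\mathsf F,\mathsf s)=(\Fr^m,\sigma)\qquad\text{and}\qquad(\mathsf F,\mathsf s)=(\Fr^{2m},\sigma\Fr^m)$$
respectively. Here $\Fr$ acts on vector bundles through the Galois group.

Let $U_n$ be the set of isomorphism classes of bundles of rank $n$ on $\bar X$ all of whose direct summands have degree $0$. These bundles form a bounded constructible family, on which $E\cong E'$ and $E\cong\sigma E'$ are constructible relations. Over a perfect field, a constructible equivalence relation has a constructible quotient \cite{Po}. So $U_n$, $U_n^\sigma$ and $U_n/\sigma$ are the sets of geometric points of constructible sets over $\FF_q$. By the rationality of zeta functions, the number of fixed points of $\Fr^m$ on each of them is exponential. On $U_n/\sigma$, this number is the mean of the numbers of fixed points of $\Fr^m$ and of $\sigma\Fr^m$ on $U_n$. So the last number is exponential too.

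By Lang's theorem, the $\mathsf F$-fixed classes correspond bijectively to bundles over the finite field. Let $h(t)$ be their generating series by rank, and let $s(t)$ be that of the classes also fixed by $\mathsf s$. By the Krull--Schmidt theorem,
\begin{equation}\label{ratio}
\frac{s(t)^2}{h(t^2)}=\prod_{n\ge1}\Big(\frac{1+t^n}{1-t^n}\Big)^{A_n}.
\end{equation}
Hence $A_n$ is exponential in both families. By Corollary \ref{linear}, so is $B_n$.

Finally, $B_n$ is the sum, over $f\mid n$, of the number of $\mathsf s$-stable $\mathsf F$-orbits of length $f$ in $\cL_{n/f}$. The term $f=1$ is $C_n^+(m)$ in the first family and $C_n^-(m)$ in the second. The number of stable orbits in $\cL_r$ of length dividing $e$ is
$$
\frac1e\sum_{j=0}^{e-1}\#\{L\in\cL_r\mid\mathsf F^eL=L=\mathsf s\mathsf F^jL\}.
$$
The group $\langle\mathsf F^e,\mathsf s\mathsf F^j\rangle$ equals $\langle\Fr^{km},\sigma\rangle$ or $\langle\sigma\Fr^{km}\rangle$, where $k$ and the alternative do not depend on $m$. So each summand is some $C_r^\pm(km)$. We conclude by M\"obius inversion and induction on $n$.
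\end{proof}

\subsection{Small Ranks}\hfill

With the notation of (\ref{low}), we have $(g-1)\log\Phi(z^2)=xz^2+\frac12yz^4+\cdots$. Expanding the logarithm of (\ref{eq-main}) up to $t^4$ gives
\begin{align*}
A_1&=B_1,& A_3&=B_3+(1+x)B_1,\\
A_2&=B_2+B_1+x,& A_4&=B_4+(1+2x)B_2+(1+x)B_1+3x^2+2x+y,
\end{align*}
which is equivalent to (\ref{low}). For $g=1$, the right hand side of (\ref{eq-main}) is $\prod_k\Psi(t^k)$, so $A_n=\sum_{m\mid n}B_m$ in every rank.

Although we have assumed $g\ge1$, the projective line gives a check on the signs. There $A_1=1$, $A_n=0$ for $n>1$, and $x=y=-1$. The formulas (\ref{low}) then give $B_2=B_3=B_4=0$, as they must.

\begin{thebibliography}{FHHSY09}

\bibitem[Art81]{Ar} J. Arthur. The trace formula in invariant form. {\em Ann. of Math. (2)} 114 (1981).

\bibitem[Bri88]{Br} M. Brion. Points entiers dans les poly\`edres convexes. {\em Ann. Sci. \'Ecole Norm. Sup. (4)} 21 (1988).

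\bibitem[CR15]{CR} G. Chenevier and D. Renard. Level one algebraic cusp forms of classical groups of small rank. {\em Mem. Amer. Math. Soc.} 237 (2015).

\bibitem[Del15]{De} P. Deligne. Comptage de faisceaux $\ell$-adiques. {\em Ast\'erisque} 369 (2015).

\bibitem[DF13]{DF} P. Deligne and Y. Flicker. Counting local systems with principal unipotent local monodromy. {\em Ann. of Math. (2)} 178 (2013).

\bibitem[Dri81]{Dr} V. Drinfeld. The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field. {\em Funct. Anal. Appl.} 15 (1981).

\bibitem[Edm70]{Ed} J. Edmonds. Submodular functions, matroids, and certain polyhedra. In {\em Combinatorial Structures and their Applications}. Gordon and Breach, 1970.

\bibitem[FHHSY09]{FHHSY} B. Feigin, K. Hashizume, A. Hoshino, J. Shiraishi and S. Yanagida. A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials. {\em J. Math. Phys.} 50 (2009).

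\bibitem[FGKV98]{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan and K. Vilonen. Geometric realization of Whittaker functions and the Langlands conjecture. {\em J. Amer. Math. Soc.} 11 (1998).

\bibitem[JY24]{JY} K. Jakob and Z. Yun. Counting absolutely indecomposable $G$-bundles. arXiv:2412.19116.

\bibitem[Kap97]{Ka} M. Kapranov. Eisenstein series and quantum affine algebras. {\em J. Math. Sci.} 84 (1997).

\bibitem[KSV17]{KSV} M. Kapranov, O. Schiffmann and E. Vasserot. The Hall algebra of a curve. {\em Selecta Math.} 23 (2017).

\bibitem[Laf02]{La} L. Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. {\em Invent. Math.} 147 (2002).

\bibitem[Mel20]{Me} A. Mellit. Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures). {\em Invent. Math.} 221 (2020).

\bibitem[MW95]{MW} C. M{\oe}glin and J.-L. Waldspurger. {\em Spectral decomposition and Eisenstein series}. Cambridge University Press, 1995.

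\bibitem[Neg21]{Ne} A. Negu\c{t}. Shuffle algebras for quivers and wheel conditions. arXiv:2108.08779.

\bibitem[NSS21]{NSS} A. Negu\c{t}, F. Sala and O. Schiffmann. Shuffle algebras for quivers as quantum groups. arXiv:2111.00249.

\bibitem[Poi83]{Po} B. Poizat. Une th\'eorie de Galois imaginaire. {\em J. Symbolic Logic} 48 (1983).

\bibitem[Sch16]{Sc} O. Schiffmann. Indecomposable vector bundles and stable Higgs bundles over smooth projective curves. {\em Ann. of Math. (2)} 183 (2016).

\bibitem[Shu22]{Shu} C. Shu. E-polynomials of generic $\GL_n\rtimes\langle\sigma\rangle$-character varieties: unbranched case. arXiv preprint, 2022.

\bibitem[SF94]{SF} A. Stoyanovsky and B. Feigin. Functional models for representations of current algebras and semi-infinite Schubert cells. {\em Funct. Anal. Appl.} 28 (1994).

\bibitem[Ta\"i17]{Ta} O. Ta\"ibi. Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula. {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)} 50 (2017).

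\bibitem[Wei74]{We} A. Weil. {\em Basic number theory}, third edition. Springer, 1974.

\bibitem[Yu23]{Yu} H. Yu. Comptage des syst\`emes locaux $\ell$-adiques sur une courbe. {\em Ann. of Math. (2)} 197 (2023).

\end{thebibliography}
\end{document}
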